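# The degree of the generalized Verschiebung in every rank and for every curve

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $X$ be a smooth projective connected curve of genus $g\ge2$ over an algebraically closed field $k$ of characteristic $p>0$. Let $K$ be its canonical bundle and $F:X\to X'$ the relative Frobenius. Pull-back is a representable morphism
$$F^*:\mathrm{Bun}_{r,e}(X')\to \mathrm{Bun}_{r,pe}(X)$$
between irreducible smooth stacks of the same dimension. Let $D_{r,e}(X)$ be the length of its generic fibre. This is the degree of the induced rational map of moduli spaces, or $0$ if $F^*$ is not dominant.

The restriction to bundles with trivial determinant is the *generalized Verschiebung* $\mathrm{Ver}_r$. Pull-back on Jacobians has degree $p^g$, and tensoring by line bundles identifies the maps between fibres of the determinant. Hence $\deg \mathrm{Ver}_r=D_{r,0}(X)/p^g$.

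### Previous results

* For $r=g=2$ the degree is $(p^3+2p)/3$, by Laszlo–Pauly ($p=2,3$), Osserman [O] and Lange–Pauly [LP].
* $\mathrm{Ver}_r$ is dominant [O]. Hoshi–Wakabayashi gave an upper bound for its degree in rank two.
* For $r=2$ and a **general** curve, Kondo–Wakabayashi (2025) computed the degree, and S. Zhang (2026) showed that it is an explicit polynomial in $p$.
* Pauly–Pham [PP, §6.2] note that this formula is available only for general curves. For arbitrary curves they use the bound $\deg\mathrm{Ver}_2<p^{3g-3}$.

I know of no computation in any rank $r\ge3$. This account rests on [PP] and on my memory of the literature.

### New results

We compute $D_{r,e}(X)$ for all $r,e,p$ and all $X$.

For $\boldsymbol\alpha=((r_1,d_1),\dots,(r_s,d_s))$, consider flags of subsheaves $0=V_0\subset\dots\subset V_s=V$ of a general bundle $V$, with $V_a/V_{a-1}$ of rank $r_a$ and degree $d_a$. They form a smooth projective scheme. Let $\chi_{\boldsymbol\alpha}$ be its Euler number. Proposition 2.2 expresses $\chi_{\boldsymbol\alpha}$ as an explicit finite sum of residues depending only on $g$ and $\boldsymbol\alpha$.

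For positive integers $\mathbf r=(r_1,\dots,r_s)$ with sum $r$, define a Laurent series in the ratios $z_a/z_{a+1}$ by
$$E_{\mathbf r,d}(z)=\prod_{a<b}\Big(1-\frac{z_a}{z_b}\Big)^{(2-2g)r_a}\sum_{d_1+\dots+d_s=d}\chi_{\boldsymbol\alpha}\,z_1^{-d_1}\cdots z_s^{-d_s}.$$

**Theorem A.**

1. *The series $E_{\mathbf r,d}$ is a rational function, invariant under simultaneous permutations of the pairs $(r_a,z_a)$. Moreover,*
$$E_{\mathbf r,d}\cdot\prod_a z_a^{\lceil d/r\rceil r_a}\prod_{a<b}(z_a-z_b)^{(2g-2)\min(r_a,r_b)}$$
*is a homogeneous polynomial. Thus an explicit finite set of the $\chi_{\boldsymbol\alpha}$ determines $E_{\mathbf r,d}$.*
2. *For every prime $p$, every curve $X$, and all $r\ge1$ and $e\in\mathbb Z$,*
$$D_{r,e}(X)=(-1)^{(r-1)(p-1)e}\,p^{r(g-1)}\sum_{s=1}^r\frac1{s!}\sum_{\substack{r_1+\dots+r_s=r\\ r_a\ge1}}\ \sum_{\substack{z_1,\dots,z_s\in\mu_p(\mathbb C)\\ \text{distinct}}}E_{\mathbf r,pe}(z).$$
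*In particular, the degree depends on the curve only through its genus.*

**Theorem B.** *For each $r$ and $g$ there is a polynomial $Q_{r,g}\in\mathbb Q[x]$ such that $\deg\mathrm{Ver}_r=p^{(r-1)(g-1)}Q_{r,g}(p)$ for every prime $p$ and every curve of genus $g$. For every curve,*
$$\deg \mathrm{Ver}_2=p^{g-1}\Big(1+\sum_{j=1}^{p-1}\big(1+\cos\tfrac{\pi j}{p}\big)^{1-g}\Big).$$
*For every curve of genus two,*
$$\deg\mathrm{Ver}_3=\frac{p^2(3p^6+14p^4+287p^2-24)}{280}.$$

### Method and credit

The starting point is the idea of [PP, §5]. The $p$-curvature is homogeneous on the space of all $t$-connections on a bundle. If the bundle is very stable, a count of connections can therefore be made at $t=0$.

We apply this to the locus of zero $p$-curvature. It degenerates to a cycle on the nilpotent cone, in which the zero section has multiplicity $D_{r,e}(X)$. We then identify the whole cycle by comparing it with cycles built from flags.

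The flag cycles are modelled on Laumon's geometric Eisenstein series. The strata in §3 are Laumon's; see also Mozgovoy–Schiffmann and Bozec. The comparison imitates the recovery of an automorphic form on $GL_r$ from its constant terms and Whittaker coefficients. Its test points are those of Hausel–Hitchin. The use of Quot schemes of $F_*L$ follows Joshi–Pauly and Wakabayashi.

### Conventions

The *class* of a sheaf is $\alpha=(r,d)$, and
$$\langle(r,d),(r',d')\rangle=rr'(1-g)+rd'-r'd.$$
Higgs fields on $V$ are the cotangent vectors to $\mathrm{Bun}$ at $V$. The bundle $V$ is *very stable* if it has no nonzero nilpotent Higgs field.

Fix an ample $\mathcal O(1)$. For each $n$, the *chart* $R_\alpha$ parametrizes bundles $V$ of class $\alpha$ with $V(n)$ globally generated and $H^1(V(n))=0$, together with a basis of $H^0(V(n))\cong k^{N_\alpha}$. It is smooth and quasi-projective, and is a $GL_{N_\alpha}$-torsor over an open substack of $\mathrm{Bun}_\alpha$. Every bounded family lies in one such substack.

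Intersection theory on stacks means equivariant intersection theory over charts, with rational coefficients [EG]. We use refined Gysin maps [Fu], the torus localization theorem [EG], and virtual localization [GP].

## 2. Flags

Let $\boldsymbol\alpha=(\alpha_1,\dots,\alpha_s)$ have sum $\alpha$, with $r_a=0$ now allowed. Let $\mathrm{Fl}_{\boldsymbol\alpha}$ be the stack of bundles with a flag of subsheaves whose graded pieces have classes $\alpha_a$. The map $\pi:\mathrm{Fl}_{\boldsymbol\alpha}\to\mathrm{Bun}_\alpha$ is projective.

This stack is open in an iterated vector bundle stack over $\prod_a\mathrm{Coh}_{\alpha_a}$. So, if nonempty, it is smooth and irreducible of dimension $\dim\mathrm{Bun}_\alpha+v(\boldsymbol\alpha)$, where
$$v(\boldsymbol\alpha)=\sum_{a<b}\langle\alpha_a,\alpha_b\rangle .$$

**Lemma 2.1.** *Given $\omega_1,\dots,\omega_s\in H^0(K)$, there is a $1$-form $\eta$ on $\mathrm{Fl}_{\boldsymbol\alpha}$, linear in the $\omega_a$, with the following property. Over any base, a Higgs field $\phi$ satisfies $\pi^*\phi=\eta$ if and only if $(\phi-\omega_a)V_a\subset V_{a-1}\otimes K$ for all $a$.*

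*Proof.* The deformation complex of a flag is
$$\bigoplus_a\mathcal End(V_a)\to\bigoplus_a\mathcal Hom(V_{a-1},V_a).$$
It is generically surjective on $X$, so its dual is injective. By Serre duality, a tuple $(\phi_a)$ of Higgs fields on the $V_a$ defines a covector. This covector vanishes exactly when $\phi_a=b_a-b_{a+1}|_{V_a}$ for some maps $b_a:V_a\to V_{a-1}\otimes K$, with $b_{s+1}=0$.

We have $\pi^*\phi=(0,\dots,0,\phi)$. Take $\eta=(\omega_1-\omega_2,\dots,\omega_{s-1}-\omega_s,\omega_s)$. The equations for $\pi^*\phi-\eta$ then read $b_a=(\phi-\omega_a)|_{V_a}$. ∎

Taking all $\omega_a=0$ shows that $\pi$ is smooth over the very stable locus. That locus is open and dense (see §3). We let $\chi_{\boldsymbol\alpha}$ be the top Chern number of a fibre over it.

To compute this number, assume all $r_a\ge1$ and fix integers $\delta_{s,1},\dots,\delta_{s,r}$ with sum $d$. A *pattern* consists of:

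* sets $I_1\subset\dots\subset I_s=\{1,\dots,r\}$ with $|I_a|=r_1+\dots+r_a$;
* integers $\delta_{a,j}\le\delta_{a+1,j}$, for $a<s$ and $j\in I_a$, with $\sum_j\delta_{a,j}=d_1+\dots+d_a$.

Call $u=(a,j)$, with $j\in I_a$, a vertex of level $a$. For $u\ne u'$, put $\kappa_{uu'}=1$ if $u'$ is one level above $u$. Put $\kappa_{uu'}=-1$ if both have the same level $a<s$, and $\kappa_{uu'}=0$ otherwise. Introduce variables
$$x_{s,j}=\epsilon_j,\qquad x_{a,j}=x_{a+1,j}+h_{a,j},\qquad x_{uu'}=x_u-x_{u'}.$$
Let $\mathsf H$ be the symmetric matrix of the quadratic form
$$\sum_{u\ne u'}\kappa_{uu'}\frac{(\xi_u-\xi_{u'})^2}{x_{uu'}(1+x_{uu'})}$$
in the variables $\xi_u$ of level less than $s$, where $\xi_{s,j}=0$.

**Proposition 2.2.** *With $\operatorname{Res}$ denoting the coefficient of $\prod h_{a,j}^{-1}$,*
$$\chi_{\boldsymbol\alpha}=\lim_{\epsilon\to0}\sum_{\rm patterns}\operatorname{Res}\ (\det\mathsf H)^g\prod_{u\ne u'}\Big(1+\frac1{x_{uu'}}\Big)^{\kappa_{uu'}(\delta_{u'}-\delta_u+1-g)} .$$

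*Proof.* Gysin pull-back gives every fibre of $\pi$ a virtual class, with virtual tangent bundle
$$T=\sum_{a<s}\big(R\mathrm{Hom}(V_a,V_{a+1})-R\mathrm{Hom}(V_a,V_a)\big).$$
By conservation of number, $\int c(T)=\chi_{\boldsymbol\alpha}$ on every fibre.

Take $V=\bigoplus_j L_j$ with $\deg L_j=\delta_{s,j}$, and localize for the torus scaling the summands. Fixed flags are sums of flags of line bundles $V_{a,j}\subset L_j$. The fixed components are therefore indexed by patterns and equal $\prod \mathrm{Sym}^{\delta_{a+1,j}-\delta_{a,j}}X$. The fixed part of $T$ is their tangent bundle.

Let $x_u$ be the equivariant first Chern class of $V_u^\vee$ at a point of $X$. Let $\theta_{uu'}$ be the theta class pulled back by $V_u^\vee\otimes V_{u'}$. Riemann–Roch gives, numerically,
$$\mathrm{ch}\,R\mathrm{Hom}(V_u,V_{u'})=e^{x_{uu'}}(\delta_{u'}-\delta_u+1-g-\theta_{uu'}).$$
For a moving summand, the total Chern class divided by the Euler class is thus
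$$(1+1/x_{uu'})^{\delta_{u'}-\delta_u+1-g}\exp\frac{\theta_{uu'}}{x_{uu'}(1+x_{uu'})}.$$

By Poincaré's formula, push-forward from $\mathrm{Sym}^nX$ to the Jacobian is multiplication by $h^{-(n+1-g)}e^{\theta/h}$ followed by the residue in $h$. So the fixed summands $R\mathrm{Hom}(V_{a,j},V_{a+1,j})$ contribute factors of the same shape. The product of the exponentials integrates over the product of Jacobians to $(\det\mathsf H)^g$. The total is a power series in $\epsilon$ with constant term $\chi_{\boldsymbol\alpha}$. ∎

For $\mathbf r=(1,r-1)$, the residues at $x=\epsilon_j$ merge into one residue at $x=0$. The substitution $y=x/(1+x)$ then gives
$$\chi_{\boldsymbol\alpha}=r^g\,[y^{\,d-rd_1}]\ \big(y^{r-1}(1-y)^2\big)^{g-1}.\tag{1}$$

## 3. The nilpotent cone

For a nilpotent Higgs bundle $(V,\phi)$, put
$$A_i=(\ker\phi^i/\ker\phi^{i-1})\otimes K^{1-i}.$$
These are vector bundles, and $\phi$ induces inclusions $\cdots\subset A_2\subset A_1=\ker\phi$. The *type* of $(V,\phi)$ is the sequence of their classes. We only consider types that occur. A type is *regular* if $\operatorname{rk}A_1=1$.

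**Lemma 3.1.** *The Higgs bundles of type $c$ form a smooth, irreducible, locally closed substack $\mathcal S_c$ of dimension $r^2(g-1)$. There is a partial order on types such that $\mathcal S_c\cap\overline{\mathcal S}_{c'}\neq\emptyset$ implies $c'\le c$.*

*Proof.* The type is equivalent to the Hilbert polynomials of the sheaves $\operatorname{coker}\phi^i$. Take $\mathcal S_c$ to be their common flattening stratum. Semicontinuity of these polynomials gives the order.

Equivalently, $\mathcal S_c$ parametrizes a flag of subbundles together with a Higgs field that lowers the flag and induces fibrewise injections $\mathrm{gr}_{i+1}\to\mathrm{gr}_i\otimes K$. Its deformation complex is $\operatorname{ad}\phi:\mathfrak p\to\mathfrak n\otimes K$, where $\mathfrak p$ preserves the flag and $\mathfrak n$ lowers it.

At the generic point of $X$, the centralizer of $\phi$ lies in $\mathfrak p$ and has dimension $\sum(\operatorname{rk}A_i)^2=\operatorname{rk}\mathfrak p-\operatorname{rk}\mathfrak n$. So $\operatorname{ad}\phi$ is generically onto, and $\mathbb H^2=0$. Hence $\mathcal S_c$ is smooth of dimension
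$$\chi(\mathfrak n\otimes K)-\chi(\mathfrak p)=-\chi(\mathcal End V)=r^2(g-1).$$

The Rees construction, combined with rescaling $\phi$, connects each point to its associated graded inside $\mathcal S_c$. Graded points are parametrized by the irreducible stack of flags $A_\bullet$. So $\mathcal S_c$ is connected. ∎

The wobbly locus is the image of the projectivized nilpotent cone, which is proper over $\mathrm{Bun}$ and has smaller dimension. So very stable bundles form a dense open substack.

For $B\in\mathbb Z$, let $U_B$ be the locus where every nonzero subsheaf of $\ker\phi$ has slope at most $B$. It is open, by properness of Quot schemes. Call a type *$B$-bounded* if $\deg A_i\le B\operatorname{rk}A_i$ for all $i$.

If $\overline{\mathcal S}_c$ meets $U_B$, then $c$ is $B$-bounded. Each class has only finitely many $B$-bounded types, because the class and the ranks of the $A_i$ determine $\sum\deg A_i$.

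**Lemma 3.2.** *Let $c$ be $B$-bounded. If $c$ is regular, then $\mathcal S_c\subset U_B$. Otherwise $\mathcal S_c\cap U_B$ contains a direct sum of two nonzero Higgs bundles.*

*Proof.* The first assertion is clear. For the second, put $\rho_i=\operatorname{rk}A_i$ and $f_i=B\rho_i-\deg A_i\ge0$. Choose a line bundle $M$ of degree $B$ and a point $x$. For $\rho_i>0$, consider
$$A_i'=M^{\oplus(\rho_i-1)}\oplus M(-f_ix)\subset M^{\oplus\rho_1}.$$
These subsheaves are nested, since $\rho_{i+1}=\rho_i$ implies $f_{i+1}\ge f_i$. The Higgs bundle $\bigoplus_i A_i'\otimes K^{i-1}$ has type $c$, lies in $U_B$, and splits into $\rho_1$ summands. ∎

Let $\mathcal N_\alpha$ be the stack of Higgs bundles of class $\alpha$ with $\phi^p=0$. It is a union of strata, so it has pure dimension $r^2(g-1)$.

A *cycle* will mean a sum $Z=\sum_c n_c(Z)[\overline{\mathcal S}_c]$ of components of $\mathcal N_\alpha$, with coefficients in a commutative $\mathbb Q$-algebra. The sum is finite over each chart. A top-dimensional Chow class, equivariant or not, is the same thing as a cycle. We write $n_0(Z)$ for the coefficient of the zero section $\{\phi=0\}$.

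## 4. A reconstruction theorem

### 4.1. Two deformations of the nilpotent cone

Points of $\mathcal N_\alpha$ are modules over $\mathcal A_0=\mathrm{Sym}(K^{-1})/(K^{-p})$, which is locally $\mathcal O[y]/(y^p)$. We use two deformations of this algebra over $\mathbb A^1=\operatorname{Spec}k[t]$, both locally free of rank $p$.

* Modules over $\mathcal A^F$ are $t$-connections whose $p$-curvature $\nabla_\partial^p-t^{p-1}\nabla_{\partial^p}$ vanishes. In an étale coordinate $x$, the algebra is $\mathcal O[t]\langle y\rangle/(y^p)$ with $[y,f]=t\,df/dx$.
* Modules over $\mathcal A^\omega$ are Higgs sheaves with $\prod_{a=1}^p(\phi-t\omega_a)=0$, where $\omega_1,\dots,\omega_p\in H^0(K)$ are general.

The canonical system is base point free and defines a separable map. So the graphs $\Gamma_a\subset T^*X$ of the $\omega_a$ meet pairwise transversally in $2g-2$ points, with no triple points.

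For either algebra $\mathcal A$, let $\mathcal M\to\mathbb A^1$ be the stack of modules that are bundles of class $\alpha$. Its fibre at $0$ is $\mathcal N_\alpha$. The next lemma is the argument of [PP, §5].

**Lemma 4.1.** *The map $\mathcal M\to\mathrm{Bun}_\alpha\times\mathbb A^1$ is finite over the very stable locus.*

*Proof.* Locally on a chart $R$, the pairs $(t,\nabla)$, or $(t,\phi)$, are the solutions of linear equations in a vector bundle. The remaining equations of $\mathcal M$ are homogeneous of degree $p$. So $\mathcal M$ is a cone, on which $t$ has degree one.

Over a very stable bundle, $t$ vanishes only at the vertex. The graded coordinate algebra modulo $t$ is therefore finite over $\mathcal O_R$. By graded Nakayama, the algebra is finite over $\mathcal O_R[t]$. ∎

### 4.2. Constant terms

Let $\alpha=\beta+\gamma$ with both ranks positive. Let $\mathbb T=\mathbb G_m$ act on $R_\alpha$ by scaling the first $N_\beta$ basis vectors. Then $R_\beta\times R_\gamma$ is open and closed in the fixed locus. Its normal bundle $N_R$ has weights $\pm1$, with multiplicities
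$$N_\beta N_\gamma-\langle\beta,\gamma\rangle\quad\text{and}\quad N_\beta N_\gamma-\langle\gamma,\beta\rangle.\tag{2}$$
Write $\mathrm{wt}(N_R)\in\mathbb Q[\hbar]$ for the product of its weights, where $\hbar$ is the equivariant parameter.

Let $Y_\alpha$ be the pull-back of $\mathcal N_\alpha$ to $R_\alpha$. The part of its fixed locus over $R_\beta\times R_\gamma$ is $Y_\beta\times Y_\gamma$. The localization theorem says that push-forward is an isomorphism
$$A_*(Y_\alpha^{\mathbb T})[\hbar^{\pm1}]\cong A^{\mathbb T}_*(Y_\alpha)[\hbar^{-1}].$$
Given a cycle $Z$, take its inverse image under this isomorphism, keep the top-dimensional part on $Y_\beta\times Y_\gamma$, and multiply by $\mathrm{wt}(N_R)$. By homogeneity, the result does not involve $\hbar$. Call it $\mathrm{CT}_{\beta,\gamma}(Z)$.

A family of cycles $(Z_\alpha)$, indexed by all classes of positive rank, is *factorizable* if
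$$\mathrm{CT}_{\beta,\gamma}(Z_{\beta+\gamma})=Z_\beta\times Z_\gamma$$
for all $\beta,\gamma$ and all charts.

### 4.3. Whittaker numbers

Let $L$ be a line bundle of degree $\ell$. Let $b:\mathcal B\to\mathrm{Bun}_\alpha$ be the stack of pairs $(V,f:V\to L)$. Over a chart, represent $R\mathrm{Hom}(V,L)$ by a map of bundles $E^0\to E^1$. Then $\mathcal B$ is the zero scheme of a section of $E^1$ on the total space of $E^0$. This defines a refined pull-back $b^!$, which takes our cycles to classes of dimension
$$m=r\ell+r(r-1)(g-1)-d.$$

For an $\mathcal A$-module $V$, the map $f$ is equivalent to a module map
$$V\to J=\mathcal Hom_{\mathcal O}(\mathcal A,L).$$
Let $P\subset\mathcal M\times_{\mathrm{Bun}}\mathcal B$ be the open locus where this map is injective. It is the scheme of submodules of $J$ of class $\alpha$, so it is **projective over $\mathbb A^1$**. Its fibre $P_0$ is the same for both algebras.

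For $\mathbf i=(i_1,\dots,i_l)$ with $1\le i_j\le r$ and $\sum i_j=m$, define
$$W_{L,\mathbf i}(Z)=\int_{P_0}\prod_j c_{i_j}(V^\vee_{x_j})\cap b^!Z .$$
The value does not depend on the points $x_j\in X$, which we take distinct and general.

Gysin maps commute, and $P$ is projective over $\mathbb A^1$. So if $Z$ is the Gysin fibre at $0$ of a class on $\mathcal M$, the number $W_{L,\mathbf i}(Z)$ can equally be computed on $P_1$.

For Higgs bundles, the product of Chern classes localizes [Fu, Ch. 14] to the degeneracy locus
$$\mathcal D=\{f,f\phi,\dots,f\phi^{r-i_j}\text{ are linearly dependent in }V_{x_j}^\vee\text{ for every }j\}.$$

Let $\Sigma\subset T^*X$ be a spectral curve of degree $r$. By duality, $J_\Sigma=\mathcal Hom_{\mathcal O_X}(\mathcal O_\Sigma,L)$ is the pull-back of $L\otimes K^{r-1}$ to $\Sigma$. Its submodules of class $\alpha$ are the $I_{\mathfrak z}J_\Sigma$ with $\mathfrak z\in\mathrm{Hilb}^m(\Sigma)$.

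**Lemma 4.2.** *The module $V=I_{\mathfrak z}J_\Sigma$ lies in $\mathcal D$ if and only if $\mathfrak z$ is a union of subschemes of length $i_j$ of the fibres $\Sigma_{x_j}$.*

*Proof.* Write $\mathcal O_{\Sigma_x}=k[y]/(q)$, and let $n_x$ be the length of $\mathfrak z\cap\Sigma_x$. The image of $V_x$ in $(k[y]/q)^*$ has codimension $n_x$. Its annihilator is an ideal of dimension $n_x$, so it is generated by a divisor of $q$ of degree $r-n_x$.

Thus $f,\dots,f\phi^{r-i}$ are dependent at $x$ exactly when $n_x\ge i$. Since $\sum i_j=m$, the lemma follows. ∎

### 4.4. Reconstruction

**Proposition 4.3.** *Let $c$ be a $B$-bounded type in $\mathcal N_\alpha$. There is a polynomial with rational coefficients which, for every factorizable family $Z$, expresses $n_c(Z_\alpha)$ in terms of the numbers $W_{L,\mathbf i}(Z_\beta)$ with $\deg L\le B$.*

*Proof.* We induct on the rank, and then on the order in the finite set of $B$-bounded types of class $\alpha$. It suffices to find a relation
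$$a_c\,n_c+\sum_{\substack{c'<c\\ c'\ B\text{-bounded}}}a_{c'}\,n_{c'}=\Theta,\qquad a_c\neq0,\tag{3}$$
with rational coefficients independent of $Z$. Here $\Theta$ must be either an allowed Whittaker number or a product of coefficients of $B$-bounded types of lower rank.

*Suppose $c$ is not regular.* By Lemma 3.2, choose $y=y_1\oplus y_2\in\mathcal S_c\cap U_B$. The types $c_1,c_2$ of the summands are $B$-bounded. In charts containing these points, take the coefficient of $\overline{\mathcal S}_{c_1}\times\overline{\mathcal S}_{c_2}$ in the factorization identity. The right side is $n_{c_1}n_{c_2}$.

Localization commutes with closed push-forward. So $\overline{\mathcal S}_{c'}$ contributes to the left side only if it contains $y$, in which case $c'\le c$ and $c'$ is $B$-bounded.

Localization also commutes with open restriction. Over the charts, $\mathcal S_{c_1}\times\mathcal S_{c_2}$ is dense in a fixed component of the smooth variety $\mathcal S_c$. Hence $a_c$ is a ratio of products of nonzero weights, and is nonzero.

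*Suppose $c$ is regular.* Take $\ell=\deg A_1\le B$. For $1\le j<r$, let $\mathbf i$ contain $r-j$ exactly $\deg A_j-\deg A_{j+1}$ times.

Every rank $r$ submodule of $J_0$ lies in $J_\Sigma$, where $\Sigma$ is the $r$-fold zero section. By Lemma 4.2, $\mathcal D\cap P_0$ is a single point. Its Higgs bundle $y$ has
$$A_j=L\Big(-\sum_{i_k>r-j}x_k\Big),$$
so $y\in\mathcal S_c\subset U_B$.

Only components through $y$ contribute to $W_{L,\mathbf i}$. The contribution of $\overline{\mathcal S}_c$ is the multiplicity of a nonempty intersection of the expected dimension zero. It is positive by [Fu, Prop. 7.1]. This gives (3) with $\Theta=W_{L,\mathbf i}(Z_\alpha)$. ∎

We now construct two factorizable families. The Whittaker numbers of both will be sums of values of
$$\Omega(z_1,\dots,z_r)=(-1)^{(g-1)\binom r2+(r-1)d}\ \frac{\prod_j\sigma_{i_j}(z)}{\sigma_r(z)^{\ell}\,\Delta(z)^{2g-2}}.$$
Here $\sigma_i$ is the $i$-th elementary symmetric polynomial and $\Delta=\prod_{a<b}(z_a-z_b)$. The function $\Omega$ is symmetric and homogeneous of degree $-d$.

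## 5. The Frobenius cycle

Take $\mathcal A=\mathcal A^F$. By Cartier descent, $\mathcal M|_{t\ne0}$ is $\mathrm{Bun}_{r,e}(X')\times\mathbb G_m$ if $d=pe$, and is empty if $p\nmid d$. Let $\overline{\mathcal C}$ be its closure in $\mathcal M$, which is flat over $\mathbb A^1$. Put
$$Z^F_\alpha=(-1)^{(r-1)(p-1)e}\,[\overline{\mathcal C}_0],$$
with $Z^F_\alpha=0$ if $p\nmid d$.

**Proposition 5.1.**

1. $n_0(Z^F_{r,pe})=(-1)^{(r-1)(p-1)e}D_{r,e}(X)$.
2. *The family $Z^F$ is factorizable.*
3. $W_{L,\mathbf i}(Z^F_\alpha)=p^{r(g-1)}\sum_{I\subset\mu_p(\mathbb C),\,|I|=r}\Omega(I)$.

*Proof.* (1) Over the very stable locus, $\overline{\mathcal C}\to\mathrm{Bun}\times\mathbb A^1$ is finite by Lemma 4.1, and has degree $D_{r,e}(X)$. Proper push-forward commutes with intersection with $t=0$. Over this locus, the special fibre is supported on the zero section. This proves (1).

(2) Let $C_\alpha$ be the pull-back of $\mathcal M_1$ to $R_\alpha$. It is smooth, being a $GL_{N_\alpha}$-torsor over an open substack of $\mathrm{Bun}(X')$. Its fixed locus over $R_\beta\times R_\gamma$ is $C_\beta\times C_\gamma$. If this is empty, both sides of the factorization identity vanish.

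Otherwise write $\beta=(r_1,pe_1)$ and $\gamma=(r_2,pe_2)$. The normal bundle $N_C$ has weights $\pm1$. Their multiplicities are given by (2), with the Euler forms evaluated on $(r_1,e_1)$ and $(r_2,e_2)$. Hence
$$\mathrm{wt}(N_R)/\mathrm{wt}(N_C)=(-1)^{(p-1)(r_1e_2+r_2e_1)}.$$

On this fixed locus, the localization of $[C_\alpha]$ is $[C_\beta\times C_\gamma]/\mathrm{wt}(N_C)$ plus terms of lower dimension. Now specialize to $t=0$. Specialization commutes with closed push-forward. It also commutes with products, since the fibre product of the two closures over $\mathbb A^1$ is flat. The sign in the definition of $Z^F$ absorbs the displayed sign, proving (2).

(3) If $p\nmid d$, the right side vanishes by homogeneity. Let $d=pe$. By Cartier descent and adjunction, $P_1$ is the Quot scheme of subsheaves $E\subset F_*L$ of class $(r,e)$. Since $R\mathrm{Hom}(F^*E,L)=R\mathrm{Hom}(E,F_*L)$, the class $b^![\mathcal M_1]$ is its usual virtual class.

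For a bundle of rank $n$ and degree $w$, the Vafa–Intriligator formula states that, when $\sum i_j$ is the virtual dimension,
$$\int_{[\mathrm{Quot}]^{\rm vir}}\prod_jc_{i_j}(E_x^\vee)=(-1)^{(g-1)\binom r2+(r-1)e}\,n^{r(g-1)}\sum_{\substack{I\subset\mu_n(\mathbb C)\\|I|=r}}\frac{\prod_j\sigma_{i_j}(I)}{\sigma_r(I)^{w+g-1}\Delta(I)^{2g-2}}.$$
For the trivial bundle over $\mathbb C$ this is proved in [MO]. It holds over $k$ by lifting the curve and using deformation invariance. For any other bundle, twist so that $w\le0$, and deform to the kernel of a surjection from $\mathcal O^n$ onto $-w$ skyscraper sheaves. Each skyscraper imposes the vanishing of a section of $E_x^\vee$, and so inserts a factor $c_r$.

For $F_*L$ we have $n=p$ and $w+g-1=\ell+p(g-1)$. Also $\sigma_r(I)^p=1$, and $(r-1)e+(r-1)(p-1)e=(r-1)d$. This gives (3). ∎

## 6. The flag cycles

Now take $\mathcal A=\mathcal A^\omega$ and flags of length $p$, with $r_a\ge0$. Let $\pi:Q\to R$ be the pull-back of $\mathrm{Fl}_{\boldsymbol\alpha}$ to a chart. On the smooth variety $(Q\times_RT^*R)\times\mathbb A^1$, consider the section $\pi^*\xi-t\eta$ of $T^*Q$, where $\xi\in T^*R$. Let $G$ be its zero scheme and $[G]^{\rm vir}$ its localized top Chern class.

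At a zero, $\xi$ kills the $GL_N$-orbit directions, so it is a Higgs field $\phi$. By Lemma 2.1, $G$ is the scheme defined by
$$(\phi-t\omega_a)V_a\subset V_{a-1}\otimes K\qquad(1\le a\le p).\tag{4}$$
The construction commutes with smooth change of chart, because the additional equations transversally cut out the additional cotangent directions. Forgetting the flag is a projective map $\mathrm{pr}$ to $\mathcal M$. The class $[G_0]^{\rm vir}$ has dimension $\dim R$, so
$$\mathrm{Eis}_{\boldsymbol\alpha}=(-1)^{v(\boldsymbol\alpha)}\,\mathrm{pr}_*[G_0]^{\rm vir}$$
is a cycle on $\mathcal N_\alpha$.

For $S\subset\{1,\dots,p\}$, define
$$Z^S_\alpha=\sum_{\boldsymbol\alpha}\mathrm{Eis}_{\boldsymbol\alpha}\prod_{a\in S}z_a^{-d_a}\Big(w_a\prod_{b\in S,\ b>a}(1-z_a/z_b)^{2-2g}\Big)^{r_a}.$$
The sum runs over $\boldsymbol\alpha$ with total class $\alpha$ and $\alpha_a=0$ for $a\notin S$. The degrees of the $V_a$ are bounded above on each chart. So the coefficients lie in
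$$\mathbb Q[[z_1/z_2,\dots,z_{p-1}/z_p]][z_1^{\pm1},\dots,z_p^{\pm1},w_1,\dots,w_p].$$

**Proposition 6.1.**

1. $n_0(\mathrm{Eis}_{\boldsymbol\alpha})=\chi_{\boldsymbol\alpha}$.
2. *The family $Z^S$ is factorizable.*
3. $W_{L,\mathbf i}(Z^S_\alpha)=\sum_{I\subset S,\,|I|=r}\Omega(z_I)\prod_{a\in I}w_a$.

*Proof.* (1) Over the very stable locus, $\pi$ is smooth. There $G_0=Q$, with excess bundle the relative cotangent bundle. Its top Chern number on a fibre is $(-1)^{v(\boldsymbol\alpha)}\chi_{\boldsymbol\alpha}$.

(2) The fixed locus of $Q$ over $R_\beta\times R_\gamma$ is the disjoint union of the $Q_{\boldsymbol\beta}\times Q_{\boldsymbol\gamma}$ with $\boldsymbol\beta+\boldsymbol\gamma=\boldsymbol\alpha$. Let $N_Q$ be the normal bundle of such a piece.

The fixed part of our section at $t=0$ is the product of the sections for $\boldsymbol\beta$ and $\boldsymbol\gamma$. The ambient normal bundle is $N_Q\oplus N_R^\vee$, and the moving part of $T^*Q$ is $N_Q^\vee$. By virtual localization, the product of the two virtual classes therefore enters the constant term with the factor
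$$\frac{\mathrm{wt}(N_R)\,\mathrm{wt}(N_Q^\vee)}{\mathrm{wt}(N_Q)\,\mathrm{wt}(N_R^\vee)}=(-1)^{v(\boldsymbol\alpha)-v(\boldsymbol\beta)-v(\boldsymbol\gamma)}.$$
Thus $\mathrm{CT}_{\beta,\gamma}(\mathrm{Eis}_{\boldsymbol\alpha})=\sum\mathrm{Eis}_{\boldsymbol\beta}\times\mathrm{Eis}_{\boldsymbol\gamma}$. The weights defining $Z^S$ are multiplicative in $\boldsymbol\alpha$, so (2) follows.

(3) We compute at $t=1$, on $\widetilde P=G_1\times_{\mathcal M}P$.

*The points.* The module $J_1$ is a line bundle on the reduced curve $\bigcup_a\Gamma_a$. So $\widetilde P$ is empty unless every $r_a\le1$. Put $I=\{a:r_a=1\}$ and $\Sigma=\bigcup_{a\in I}\Gamma_a$.

Over any Artinian base, (4) gives $\prod_{a\in I}(\phi-\omega_a)=0$ generically on $X$, hence everywhere. So $V\subset J_\Sigma$, and $\widetilde P$ maps to $\mathrm{Hilb}^m(\Sigma)$. By Lemma 4.2, a point $\mathfrak z$ of $\mathcal D$ is a choice of subsets $I_j\subset I$ of size $i_j$, namely the sheets occupied by $\mathfrak z$ over $x_j$.

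These points are reduced. Near $x_j$, the bundle $V$ is a sum of eigenlines, and the degeneracy matrix is $(\lambda_a\,\omega_a(x_j)^n)$ with $a\in I$ and $0\le n\le r-i_j$. Here $\lambda_a$ is a unit for $a\notin I_j$. For $a\in I_j$, it is the local coordinate on the Hilbert scheme recording the position of the point on $\Gamma_a$. By Vandermonde's formula, the maximal minors generate the ideal $(\lambda_a)_{a\in I_j}$.

*The flags.* We determine the flags above such a $\mathfrak z$, and above any deformation of it over an Artinian local ring $A$. Regard $V$ as a sheaf on $T^*X$. By (4), its $a$-th graded piece is supported on $\Gamma_a$, so the flag is forced away from the crossings.

At a crossing of $\Gamma_a$ and $\Gamma_b$ with $a<b$, let $y_a,y_b$ be their local equations and $M$ the stalk of $V$. The flag is a submodule $M'$ with $A$-flat quotient and
$$y_bM\subset M'\subset\ker(y_a|_M).$$
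Apart from $M=0$, there are three cases.

* If $a,b\in I$, then $M$ is locally $A[y_a,y_b]/(y_ay_b)$, and $M'=y_bM$.
* If $a\notin I$ and $b\in I$, then $M'=0$.
* If $a\in I$ and $b\notin I$, then $M/y_bM=A$. So either $M'=M$ or $M'=y_bM$.

Hence $\widetilde P\to\mathrm{Hilb}^m(\Sigma)$ is étale at these points. So $\widetilde P$ is smooth of the expected dimension there, and each point counts once, before the sign $(-1)^{v(\boldsymbol\alpha)}$.

*The weights.* Write $I=\{a_1<\dots<a_r\}$. If we always choose $M'=M$ in the third case, then
$$d_{a_n}=\ell+(n-1)(2g-2)-\#(\mathfrak z\cap\Gamma_{a_n}).$$
Each choice $M'=y_bM$ moves one unit of degree from $a$ to $b$. It is allowed in $Z^S$ exactly when $b\in S$. Finally,
$$v(\boldsymbol\alpha)\equiv(g-1)\binom r2+(r-1)d+\sum_{b\notin I}d_b\pmod2 .$$
The signed count for $I$, weighted by $\prod z_a^{-d_a}$, is therefore
$$(-1)^{(g-1)\binom r2+(r-1)d}\,\frac{\prod_j\sigma_{i_j}(z_I)}{\sigma_r(z_I)^\ell}\prod_{\substack{a<b\\a,b\in I}}z_b^{2-2g}\prod_{\substack{a<b\\a\in I,\ b\in S\setminus I}}\Big(1-\frac{z_a}{z_b}\Big)^{2g-2}.$$
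Multiplying by the remaining factors in the definition of $Z^S$ gives $\Omega(z_I)\prod_{a\in I}w_a$. ∎

## 7. Proof of Theorem A

The zero section of class $\alpha=(r,d)$ is $B$-bounded for $B=\lceil d/r\rceil$. Let $\Pi$ be the polynomial that Proposition 4.3 attaches to it, and put
$$\Phi(z,w)=n_0\big(Z_\alpha^{\{1,\dots,p\}}\big).$$
By Proposition 6.1, $\Phi$ is $\Pi$ evaluated at sums $\sum_I\Omega(z_I)\prod_{a\in I}w_a$ with $\ell\le B$. So $\Phi$ is rational in $z$, polynomial in $w$, and symmetric in the pairs $(z_a,w_a)$.

The same polynomial $\Pi$ computes $n_0(Z^S_\alpha)$. Hence $n_0(Z^S_\alpha)$ is obtained from $\Phi$ by setting $w_b=0$ for $b\notin S$. By Proposition 6.1(1), the coefficient of $\prod_{a\in S}w_a^{r_a}$ in $\Phi$, with all $r_a\geq1$, is therefore $E_{\mathbf r,d}(z_S)$.

This coefficient is a linear combination of products $\prod_k\Omega(z_{I_k})$ in which each $a$ belongs to exactly $r_a$ of the sets $I_k$. At most $\min(r_a,r_b)$ of these sets contain both $a$ and $b$. Together with $\ell\le B$, this proves part (1) when $s\le p$. By Proposition 2.2, $E_{\mathbf r,d}$ does not depend on the characteristic, so part (1) holds for all $s$.

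Now let $d=pe$. Substitute $z_a=\exp(2\pi ia/p)$ and $w_a=p^{g-1}$. The numbers in Proposition 6.1(3) become those in Proposition 5.1(3). Since $Z^F$ is factorizable, applying $\Pi$ gives
$$n_0(Z^F_\alpha)=\Phi(z,w).$$
Proposition 5.1(1) identifies the left side. Expanding the right side in $w$ and using its symmetry gives part (2). ∎

## 8. Proof of Theorem B

### Polynomiality

Let $\mathcal R_s$ be the $\mathbb Q$-algebra generated by the functions $z_a/(z_a-z_b)$ with $a\neq b$ in $\{1,\dots,s\}$. We first show that $E_{\mathbf r,0}\in\mathcal R_s$.

Write $E_{\mathbf r,0}=P/\Delta^M$ with $P$ a polynomial. A general bundle of degree zero is semistable, so $E_{\mathbf r,0}$ is a power series in the $z_a/z_{a+1}$. Every monomial $z^\nu$ of $P$ therefore satisfies
$$\nu_1+\dots+\nu_j\ge M\binom j2,$$
with equality for $j=s$. By the symmetry in Theorem A(1), the same inequality holds for every set of $j$ indices.

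Hall's marriage theorem now lets us assign each of $M$ copies of each pair $\{a,b\}$ to one of its members, so that $a$ receives $\nu_a$ copies. Thus $z^\nu=\prod_{a<b}z_a^{k_{ab}}z_b^{M-k_{ab}}$ with $0\le k_{ab}\le M$. Hence $z^\nu/\Delta^M\in\mathcal R_s$.

Let $f\in\mathcal R_s$, and let $z_1,\dots,z_{s-1}$ be distinct $n$-th roots of unity. The residue theorem for $f\cdot n\,dz_s/(z_s(z_s^n-1))$ gives, for every $n\ge1$,
$$\sum_{z_s\in\mu_n\setminus\{z_1,\dots,z_{s-1}\}}f=n\,f|_{z_s=0}-\sum_{a<s}\operatorname*{Res}_{x=0}\ f|_{z_s=z_ae^x}\,\frac{n\,dx}{e^{nx}-1}.\tag{5}$$
The right side lies in $\mathcal R_{s-1}[n]$. By induction, the sum of $f$ over distinct tuples is a polynomial in $n$. It is divisible by $n$, because the last summation is of a constant. Theorem A(2), divided by $p^g$, gives the first assertion.

### Rank two

We have $E_{(r),0}=1$. Formula (1) gives
$$E_{(1,r-1),0}=\sum_{y^r=z_1/z_2}\Big(\frac{r\,y^{r-1}}{(1+y+\dots+y^{r-1})^2}\Big)^{g-1}.$$
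For $r=2$ and $y=e^{i\vartheta}$, the summand is $(1+\cos\vartheta)^{1-g}$. Theorem A now gives the stated formula. For $g=2$ it equals $(p^3+2p)/3$, in agreement with [O, LP].

### Rank three, genus two

Put $s_{ab}=2-z_a/z_b-z_b/z_a$. By (1), $E_{(1,2),0}=18/s_{12}$.

Next, $\Delta^2E_{(1,1,1),0}=z_2^2z_3^4\sum\chi_{\boldsymbol\alpha}z^{-\mathbf d}$ is a symmetric sextic. By stability of the general bundle, all its exponents lie between $1$ and $3$. So it equals
$$C\sum_{\rm sym}z_1z_2^2z_3^3+C'(z_1z_2z_3)^2 .$$

The number $C$ is $\chi_{\boldsymbol\alpha}$ for $\mathbf d=(-1,0,1)$, where $v=1$. Localize $\int c_1(T)$ as in Proposition 2.2, with $V=\mathcal O^3$. Each ordering $(i,j,k)$ gives two fixed components, $X$ and $X\times X$. With $\tau=(\epsilon_j-\epsilon_k)/(\epsilon_i-\epsilon_j)$, they contribute
$$10\tau+2\tau^2\qquad\text{and}\qquad-40-26\tau-16\tau^{-1}-2\tau^2 .$$
Both $\tau$ and $\tau^{-1}$ sum to $-3$ over the six orderings. Hence $C=-144$.

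To find $C'$ we may assume $p\ge3$. By Lemma 4.1, $\sum_{\mathbf d}(-1)^v\chi_{\boldsymbol\alpha}$ is the degree of $\sum_{\mathbf d}\mathrm{pr}_*[G_1]^{\rm vir}$ over the very stable locus. This cycle is the Hitchin fibre of the nodal curve $\Gamma_1\cup\Gamma_2\cup\Gamma_3$. Indeed, line bundles are dense in that fibre, and §6 shows that each carries a scheme-theoretically unique flag.

By Bézout's theorem, as in [PP, §5.2], the degree of this fibre is $2^33^5=1944$. Every $v$ here is odd, so $6C+C'=-1944$. Therefore
$$E_{(1,1,1),0}=\frac{1944-144(s_{12}+s_{13}+s_{23})}{s_{12}s_{13}s_{23}}.$$

The required sums over distinct triples in $\mu_p$ follow from (5); the first is the genus two Verlinde sum for $SL_3$:
$$\frac1p\sum\frac1{s_{12}s_{13}s_{23}}=\frac{(p^2-1)(p^2-4)(p^2+47)}{30240},\qquad \frac1p\sum\frac1{s_{12}s_{13}}=\frac{(p^2-1)(p^2-4)}{180}.$$
Over distinct pairs, $\frac1p\sum 1/s_{12}=(p^2-1)/12$. Theorem A gives
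$$\deg\mathrm{Ver}_3=p^2\Big(1+\frac32(p^2-1)+\frac{(p^2-1)(p^2-4)(3p^2+29)}{280}\Big),$$
which is the stated polynomial. Its values at $p=2,3,5$ are $22$, $189$ and $5605$. ∎
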